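\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\maxcut}{\textrm{Maximum Cut}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{^{\mathsf T}}

\title{Maximum Cut on Unit Interval Graphs is W[1]-hard\\
and Solvable in Quasi-polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barsukov and Roy~\cite{BR} proved that Maximum Cut is NP-complete on interval graphs of interval count two. For interval count one, that is, for unit interval graphs, it has remained open whether the problem is polynomial or NP-complete. We show that it is neither, under standard assumptions. It is W[1]-hard when parameterized by the independence number, so it has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W[1]}$. It can also be solved exactly in time $2^{O(\log^4N)}$ on $N$ vertices, so it is not NP-hard unless all of NP is solvable in quasi-polynomial time. Both statements hold for every fixed finite set of positive interval lengths.
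\end{abstract}

\noindent\textbf{Keywords:} maximum cut, unit interval graph, interval count, parameterized complexity, quasi-polynomial time

\section{Introduction}

In the $\maxcut$ problem, the vertices of a graph have to be colored with two colors so that as many edges as possible have differently colored ends.

Adhikary et al.~\cite{ABMR} showed that the problem is NP-complete on interval graphs. The number of interval lengths needed for NP-completeness was then lowered to four by de Figueiredo et al.~\cite{FMOS} and to two by Barsukov and Roy~\cite{BR}. On the approximation side, Ahn et al.~\cite{ADKL} beat the Goemans--Williamson ratio on interval graphs, and approximation schemes were recently found by Ahmadzadeh and Alimi~\cite{AA} and by DeHaan and Lee~\cite{DL}.

The case of a single length is still listed as open in~\cite{AA}. Two polynomial-time algorithms were proposed for it~\cite{BKN,BES}, and both turned out to be wrong~\cite{BFGKN,KMN}. To our knowledge, no hardness result is known for this case, and the fastest exact algorithm is that of Kratochv\'il et al.~\cite{KMN}, which takes time $2^{\tilde O(\sqrt N)}$ on $N$ vertices. Our first theorem extends intractability from interval count two to interval count one.

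\begin{theorem}\label{th:hard}
$\maxcut$ on unit interval graphs is $\mathrm{W[1]}$-hard when parameterized by the independence number. In particular, it has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W[1]}$. Moreover, there are constants $\varepsilon,\delta>0$ such that an algorithm for it with running time $2^{O((\log N)^{1+\varepsilon})}$ would solve $3$-SAT on $n$ variables in time $2^{O(n^{1-\delta})}$.
\end{theorem}

Theorem~\ref{th:hard} does not give NP-completeness. The second theorem shows that NP-completeness should not be expected.

\begin{theorem}\label{th:algo}
Let $c\geq1$ be an integer. A maximum cut of an $N$-vertex interval graph with no induced $K_{1,c+1}$ can be found deterministically in time $2^{O(c^3\log^4N)}$.
\end{theorem}

Barsukov and Roy~\cite[Question~1]{BR} asked for the complexity of $\maxcut$ when the lengths come from a fixed finite set. An interval of length at most $\rho$ meets at most $\rho+2$ pairwise disjoint intervals of length at least $1$. So the two theorems give the following answer for positive lengths.

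\begin{corollary}\label{cor:fixed}
Fix a non-empty finite set $C$ of positive reals. On interval graphs that have a model with all lengths in $C$, $\maxcut$ is solvable in time $2^{O(\log^4N)}$. It is not NP-hard unless every problem in NP has a quasi-polynomial algorithm, and it is not in P unless $\mathrm{FPT}=\mathrm{W[1]}$.
\end{corollary}

Refutations of the Exponential Time Hypothesis have recently been announced, as reported in~\cite[Section~1.1]{AA}. We do not assume that hypothesis. A $2^{o(n)}$ algorithm for $3$-SAT is not known to imply either of the two consequences in Theorem~\ref{th:hard}.

\section{Preliminaries}

For a graph $G$, let $A=A_G$ be its adjacency matrix \emph{plus the identity matrix}. A \emph{coloring} is a vector $s\in\{-1,1\}^{V(G)}$, where $1$ is Red and $-1$ is Blue. Its \emph{energy} is $s\T As$, and its cut value is
\[
\tfrac12|E(G)|+\tfrac14\bigl(|V(G)|-s\T As\bigr).
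\]
So the maximum cuts are the colorings of minimum energy, which we call \emph{optimal}. We write $[P]$ for $1$ if the statement $P$ holds and for $0$ otherwise.

We describe unit interval graphs by \emph{layouts}, a form of the bubble model of Heggernes et al.~\cite{HMP}. A layout gives each vertex a \emph{column} $i\in\Z$ and a \emph{height} $h\in(0,1)$, and the vertex is represented by the interval $[i+h,i+h+1]$. Two vertices are then adjacent exactly when
\begin{itemize}
\item they are in the same column, or
\item they are in consecutive columns, and the one in the later column is not higher than the other.
\end{itemize}
Only the order of the heights matters. Ties can be broken without changing the graph by putting vertices of later columns lower. Columns are cliques, so their number bounds the independence number.

A \emph{block} is a set of vertices with the same column and height. A \emph{rail} on $p$ consecutive columns consists of blocks $Z_1,\dots,Z_{2p}$. Its $i$th column contains $Z_{2i-1}$ and $Z_{2i}$, and the order of the heights is
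\[
Z_1<Z_3<\dots<Z_{2p-1}<Z_2<Z_4<\dots<Z_{2p}.
\]
Two of these blocks are adjacent exactly when their indices are consecutive. The blocks $Z_1,Z_{2p}$ are the \emph{ends}, and the others are \emph{interior}. If a vector has sum $X_t$ on $Z_t$, then the rail contributes
\begin{equation}\label{eq:rail}
\sum_{t=1}^{2p}X_t^2+2\sum_{t=1}^{2p-1}X_tX_{t+1}
=\sum_{t=1}^{2p-1}(X_t+X_{t+1})^2-\sum_{t=2}^{2p-1}X_t^2
\end{equation}
to the quadratic form of $A$. If a rail lies below a set of other vertices, then its two blocks in column $i$ are adjacent to exactly those vertices of the set that lie in columns $i-1$ and $i$.

We reduce from the following problem. An instance of \emph{Vector Sum} consists of non-empty lists $\mathcal F_1,\dots,\mathcal F_K\subset\Z^d$. Each list has at most $q$ vectors, and all entries have absolute value at most $q$. The question is whether one can choose $F^j\in\mathcal F_j$ for all $j$ so that $F^1+\dots+F^K=0$.

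\section{Background}

The reductions of~\cite{ABMR,FMOS,BR} start from $\maxcut$ on cubic graphs. They represent vertices and edges by pairwise disjoint gadgets. These are made of large groups of identical intervals, whose colors alternate in a maximum cut. Information travels along long intervals. A gadget has about as many Red as Blue intervals, so a long interval can pass over it almost without effect. In~\cite{BR}, long intervals are $53n-3$ times as long as short ones for a cubic graph on $n$ vertices, and each passes over many gadgets.

With a single length, an interval meets at most two pairwise disjoint intervals, so this way of carrying information is lost. By Theorem~\ref{th:algo}, it cannot be restored with any length ratio $N^{o(1)}$, unless all of NP is solvable in time $2^{n^{o(1)}}$. From these reductions we keep the use of alternating chains of large blocks, which appear here as rails.

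Kratochv\'il et al.~\cite{KMN} solve $\maxcut$ in time $O(N^{m+5})$ when the bubble model has $m$ columns. In our reduction the number of columns depends only on the parameter. Hence the exponent cannot be made independent of $m$ unless $\mathrm{FPT}=\mathrm{W[1]}$.

\section{Overview of the reduction}

A \emph{program} consists of a graph $G$ with a layout and, for each vertex $v$, a range $\{a_v,\dots,b_v\}\subset\Z$ and a convex integer-valued \emph{cost} $f_v$ on this range. The task is to minimize
\[
\Phi(x)=x\T A_Gx+\sum_vf_v(x_v)
\]
over the integer vectors $x$ within the ranges. The \emph{field gadget} and the \emph{counter gadget} turn any program with moderate numbers into an unweighted instance of $\maxcut$ on a unit interval graph.

We then encode Vector Sum by a program. Each list has a \emph{selection gadget}. This is a rail whose costs force it into one of several states, one for each vector of the list. Different selection gadgets occupy different columns, and all of them lie below one \emph{transmission gadget}, a power of a path with quadratic costs. Minimizing over the variables of the transmission gadget creates a bilinear interaction between every two selection gadgets. We tune this interaction to be the inner product of the two selected vectors, so that the total becomes a multiple of $\|F^1+\dots+F^K\|^2$.

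The interaction decays exponentially with the distance, and we compensate by scaling. The scaling factor depends on $K$ and $d$ but not on $q$. The resulting graph therefore has $2^{(K+d)^{O(1)}}q^{O(1)}$ vertices.

\section{Gadgets}

\paragraph*{Field gadget}
This gadget adds an arbitrary linear term to the energy.

\begin{lemma}\label{lem:field}
Let $G$ have $n$ vertices and a layout in columns $1,\dots,m$. Let $\phi\in\Z^{V(G)}$ have entries of absolute value at most $F$. In time polynomial in $n+m+F$ one can compute a graph $H$ with a layout in $m+5$ columns and an integer $c_0$ such that
\[
\min_s s\T A_Hs=c_0+\min_s\bigl(s\T A_Gs+2\phi\T s\bigr).
\]
\end{lemma}

\begin{proof}
Break ties, and let $v_1,\dots,v_n$ be the vertices of $G$ from the lowest to the highest. Put $\Lambda=2nF+n+1$ and $D=(2n+2)\Lambda$.

\emph{The padding.} For $0\le i\le m+1$ and $0\le t\le n$, add a block $P_{i,t}$ in column $i$. It lies above $v_1,\dots,v_t$ and below $v_{t+1},\dots,v_n$, and for fixed $t$ the heights increase with $i$. Start with all sizes equal to $\Lambda$. Then, for each $t\geq1$, if $v_t$ is in column $i$, add $\phi(v_t)$ to $|P_{i+1,t-1}|$ and subtract it from $|P_{i+1,t}|$.

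A vertex $v_t$ in column $i$ is adjacent to $n+1$ padding blocks in column $i$, to $t$ in column $i+1$, and to $n-t+1$ in column $i-1$. It is adjacent to $P_{i+1,t-1}$ but not to $P_{i+1,t}$. Of the two blocks modified for any other vertex, it is adjacent to both or to neither. So $v_t$ has exactly $D+\phi(v_t)$ neighbors in the padding.

The closed neighborhood of a vertex of $P_{i,t}$ contains at most $(n+1)+t+(n-t)=2n+1$ padding blocks. It therefore contains at most $D-\Lambda+2nF$ padding vertices.

Call the vertices of $G$ and of the padding \emph{inner}, and let $R$ be their number. Note that $R\geq D$.

\emph{The frame.} Let $p=m+5$ and $M=(3p+5)R^2$. Below all inner vertices, add a rail $Z_1,\dots,Z_{2p}$ on columns $-1,\dots,m+3$. For interior blocks, the size $w_t$ of $Z_t$ is $M$ if $t$ is odd and $M+D/2$ if $t$ is even. For the ends, $w_1=w_2$ and $w_{2p}=w_{2p-1}$. This completes $H$.

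The frame is \emph{standard} if its odd blocks are Red and its even blocks are Blue. In that case the colors of the frame neighbors of any inner vertex sum to $-D$.

We claim that some optimal coloring has a standard frame. Let $X_t$ be the sum of the colors on $Z_t$, and let $E'$ be the energy plus the constant $\sum_{t=2}^{2p-1}w_t^2$. By~\eqref{eq:rail},
\[
E'=\sum_{t=1}^{2p-1}(X_t+X_{t+1})^2+\sum_{t=2}^{2p-1}(w_t^2-X_t^2)
+2\sum_{i=1}^p(X_{2i-1}+X_{2i})\psi_i+E_{\rm in}.
\]
Here $\psi_i$ is the sum of the colors of the inner neighbors of $Z_{2i}$, and $E_{\rm in}$ is the energy of the inner vertices. We have $|\psi_i|\le R$, $\psi_1=\psi_p=0$ and $|E_{\rm in}|\le R^2$.

A standard frame gives $E'\le 2p(D/2)^2+2DR+R^2\le(p+3)R^2$. Since $y^2+2y\psi_i\geq y^2/2-2R^2$ for all $y$, every optimal coloring satisfies
\[
\frac12\sum_{t=1}^{2p-1}(X_t+X_{t+1})^2+\sum_{t=2}^{2p-1}(w_t^2-X_t^2)\le(3p+4)R^2<M.
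\]
If $|X_t|<w_t$, then $w_t^2-X_t^2\geq M$. So the interior blocks are monochromatic, and the first sum shows that their colors alternate. After exchanging Red and Blue if necessary, they have their standard colors. The ends affect only the terms $(X_1+X_2)^2$ and $(X_{2p-1}+X_{2p})^2$, which vanish for the standard colors. This proves the claim.

Now let $s$ be any coloring with a standard frame and an entirely Red padding. For every padding vertex $u$,
\[
(A_Hs)_u\le(D-\Lambda+2nF)+n-D<0.
\]
Turning a set $Y$ of padding vertices Blue changes the energy by $-4\one_Y\T A_Hs+4\one_Y\T A_H\one_Y$. This is non-negative, because $A_H$ has non-negative entries. So some optimal coloring has a standard frame and a Red padding. For such colorings, the colors of the neighbors of $v_t$ outside $G$ sum to $\phi(v_t)$, and the lemma follows.
\end{proof}

\paragraph*{Counter gadget}
A block whose vertices have different linear terms acts as an integer variable with a convex cost.

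\begin{lemma}\label{lem:counter}
Consider a program in $m$ columns. Suppose that $W$ bounds $m$, the number of variables, and the absolute values of all range endpoints and costs. In time polynomial in $W$ one can compute a graph $H$ with a layout in $m+5$ columns and an integer $c_1$ such that the minimum energy of $H$ is $4\min\Phi+c_1$.
\end{lemma}

\begin{proof}
Let $A$ be the matrix of the program, and put $e_v=a_v+b_v$. Replace each vertex $v$ by a block of $b_v-a_v$ vertices, and give the $k$th of them the coefficient
\[
\phi=f_v(a_v+k)-f_v(a_v+k-1)+(Ae)_v.
\]
Suppose that exactly $x_v-a_v$ vertices of the block of $v$ are Red. The sum of the colors on this block is $2x_v-e_v$, so the energy is
\[
(2x-e)\T A(2x-e)=4x\T Ax-4(Ae)\T x+e\T Ae.
\]
By convexity, for given $x$ the term $2\phi\T s$ is smallest when the Red vertices come first in each block. It then equals $4\sum_vf_v(x_v)+4(Ae)\T x$ plus a constant. The two terms add up to $4\Phi(x)$ plus a constant. Apply Lemma~\ref{lem:field}.
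\end{proof}

\paragraph*{Transmission gadget}
This gadget has variables $y_1,\dots,y_{mr}$, where $m\geq2$ and $r\geq1$. For $1\le k\le r$, the variable with index $(i-1)r+k$ lies in column $i$, at a height that depends only on $k$ and increases with $k$. Two distinct indices are then adjacent exactly when they differ by at most $r$. Each variable has cost $\kappa y_t^2$, where $\kappa=10r+1$. The gadget thus contributes $y\T Qy$ to $\Phi$, where
\[
Q_{st}=[\,|s-t|\le r\,]+\kappa[s=t].
\]
The first summand defines a symmetric non-negative matrix with row sums at most $2r+1$. Hence $y\T Qy\geq8r\|y\|^2$, and $Q$ is invertible.

For $2\le i\le m$, the \emph{window} $W_i$ is the set of the $2r$ indices in columns $i-1$ and $i$. We write $\one_i$ for its indicator vector.

Part~(i) of the next lemma is a case of the classical description of inverses of band matrices~\cite{Asplund}. Part~(ii) says that windows suffice to send any signal in both directions.

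\begin{lemma}\label{lem:trans}
There are linear maps $u,v\colon\Q^{mr}\to\Q^r$, computable in time polynomial in $mr$, with the following properties.
\begin{enumerate}
\item[(i)] If the support of $b$ lies entirely to the left of the support of $b'$, then $b\T Q^{-1}b'=\langle u(b),v(b')\rangle$.
\item[(ii)] The map $b\mapsto(u(b),v(b))$ sends the span of any $2r$ consecutive vectors $\one_i,\dots,\one_{i+2r-1}$ onto $\Q^r\times\Q^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the space of rational sequences $(x_t)_{t\in\Z}$ that satisfy
\begin{equation}\label{eq:rec}
\kappa x_t+x_{t-r}+x_{t-r+1}+\dots+x_{t+r}=0
\end{equation}
for all $t$. Any $2r$ consecutive terms can be chosen freely and determine the sequence, so $\dim\mathcal S=2r$. The $t$th column of $Q^{-1}$, extended by zeros, satisfies~\eqref{eq:rec} at every index in $\{1,\dots,mr\}$ other than $t$.

For $1\le k\le r$, let $u^k\in\mathcal S$ be given by $u^k_t=[t=k]$ for $1-r\le t\le r$. Running the recurrence from the left gives
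\[
(Q^{-1})_{st}=\sum_{k=1}^ru^k_s\,(Q^{-1})_{kt}\qquad\text{for }s\le t.
\]
The $k$th column of $Q^{-1}$, extended by zeros, satisfies~\eqref{eq:rec} at $r+1,\dots,mr$. So it agrees on the indices $1,\dots,mr+r$ with a sequence $v^k\in\mathcal S$. As $Q^{-1}$ is symmetric, $(Q^{-1})_{kt}=v^k_t$. Define $u(b)_k=\sum_tb_tu^k_t$ and $v(b)_k=\sum_tb_tv^k_t$. This proves~(i). All the numbers needed are obtained by one matrix inversion and by running~\eqref{eq:rec} for at most $mr$ steps, which takes polynomial time.

The $u^k$ are linearly independent, and so are the $v^k$. A sequence lying in both spans vanishes at $1-r,\dots,0$ and at $mr+1,\dots,mr+r$. Its restriction to $\{1,\dots,mr\}$ is then in the kernel of $Q$, so the sequence is zero. Hence the $u^k$ and $v^k$ together form a basis of $\mathcal S$. To prove~(ii), it remains to show that the sums over $2r$ consecutive windows form a basis of the dual space $\mathcal S^*$.

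Let $\chi(\zeta)=\kappa\zeta^r+1+\zeta+\dots+\zeta^{2r}$. Sending $\zeta^t$ to the functional $x\mapsto x_t$ identifies the algebra $\mathcal R=\Q[\zeta]/(\chi)$ with $\mathcal S^*$. Put $\rho=\zeta^r$ and $\omega=1+\zeta+\dots+\zeta^{2r-1}$. The sum over $W_{i+k}$ corresponds to $\zeta^{(i-2)r+1}\omega\rho^k$.

The element $\zeta$ is invertible in $\mathcal R$, because $\chi(0)=1$. The element $\omega$ is invertible too: its roots lie on the unit circle, where $|\chi|\geq\kappa-(2r+1)>0$. So it suffices to show that $1,\rho,\dots,\rho^{2r-1}$ is a basis of $\mathcal R$, which holds if $\rho$ generates $\mathcal R$ as an algebra. Expanding $(\zeta-1)\chi(\zeta)=0$ gives
\[
\zeta\cdot\rho(\kappa+\rho)=\kappa\rho+1.
\]
At a root of $\chi$, the equality $\rho=-\kappa$ would imply $\kappa^2=1$. Hence $\rho(\kappa+\rho)$ is invertible. In a finite-dimensional algebra the inverse of an element is a polynomial in that element. Therefore $\zeta$ is a polynomial in $\rho$.
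\end{proof}

\paragraph*{Selection gadget}
This gadget is a rail on $p\geq2$ columns whose blocks are single variables $X_1,\dots,X_{2p}$. It has \emph{states} $a=1,\dots,q'$. Each state has integer \emph{outputs} $\sigma_1(a),\dots,\sigma_p(a)$ with $\sigma_1(a)=\sigma_p(a)=0$, and an integer \emph{price} $\gamma(a)$. Let $B\geq1$ bound the absolute values of all outputs and prices, and let $U\geq3B$ be an integer.

The \emph{targets} of state $a$ are
\[
\xi_{2i-1}(a)=4Ua,\qquad\xi_{2i}(a)=-4Ua+\sigma_i(a)\qquad(1\le i\le p).
\]
The range of $X_t$ runs from its smallest to its largest target. The two ends have cost $0$. An interior variable $X_t$ has cost $f_t(x)=x^2+\pi_t(x)$, where
\[
\pi_t(x)=\max_a\Bigl(\gamma_t(a)+3U|x-\xi_t(a)|-(x-\xi_t(a))^2\Bigr),
\]
with $\gamma_2=\gamma$ and $\gamma_t=0$ for $t\neq2$. By~\eqref{eq:rail}, the gadget contributes
\[
\sum_{t=1}^{2p-1}(X_t+X_{t+1})^2+\sum_{t=2}^{2p-1}\pi_t(X_t)
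\]
to $\Phi$.

\begin{lemma}\label{lem:select}
Each cost $f_t$ is convex and integer-valued. For interior $t$ we have $\pi_t(\xi_t(a))=\gamma_t(a)$. If an integer $x$ in the range of $X_t$ is not a target, then $\pi_t(x)\geq U/2+\min_a\gamma_t(a)$.
\end{lemma}

\begin{proof}
For interior $t$, the cost $f_t$ is the maximum of the convex integer-valued functions
\[
2\xi_t(a)x-\xi_t(a)^2+\gamma_t(a)+3U|x-\xi_t(a)|.
\]
Distinct targets of $X_t$ are at distance $\Delta\geq4U-2B\geq3U+1$. So at $x=\xi_t(a)$, the term of any other state in $\pi_t$ is at most $B+\Delta(3U-\Delta)\le B-\Delta\le-B$, while the term of $a$ equals $\gamma_t(a)$.

Consecutive targets are at distance at most $4U+2B\le5U$. So if $x$ is not a target, its distance $\Delta$ to the nearest one satisfies $1\le\Delta\le5U/2$. Then $\Delta(3U-\Delta)\geq U/2$.
\end{proof}

\section{Construction of the graph}\label{sec:construction}

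Let $\mathcal F_1,\dots,\mathcal F_K\subset\Z^d$ be an instance of Vector Sum. Put
\[
r=d+4K,\qquad p=2r+4,\qquad m=K(p+1),\qquad e_j=(j-1)(p+1)+1.
\]
Take a transmission gadget with parameters $m$ and $r$. Below it, for $1\le j\le K$, place a selection gadget $X_{j,1},\dots,X_{j,2p}$ on columns $e_j+1,\dots,e_j+p$. Consecutive selection gadgets are separated by one column, so they are not adjacent. The variables $X_{j,2i-1}$ and $X_{j,2i}$ are adjacent to exactly those transmission variables whose indices lie in $W_{e_j+i}$.

We call $W_{e_j+1}$ and $W_{e_j+p}$ the \emph{end windows} of gadget $j$. Its \emph{middle windows} are the $2r$ windows $W_{e_j+i}$ with $3\le i\le p-2$. The middle windows of one gadget cover a stretch of indices that is disjoint from all end windows and from the middle windows of all other gadgets.

\paragraph*{Signals}
Let $u,v$ be the maps of Lemma~\ref{lem:trans}. Let $\mathcal A\subseteq\Q^r$ be the orthogonal complement of the vectors $v(\one_i)$, where $W_i$ runs over the $2K$ end windows. Define $\mathcal B$ in the same way from the vectors $u(\one_i)$. Both spaces have codimension at most $2K$, so the inner product on $\mathcal A\times\mathcal B$ has rank at least $r-4K=d$. Choose $\alpha_1,\dots,\alpha_d\in\mathcal A$ and $\beta_1,\dots,\beta_d\in\mathcal B$ with
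\[
\langle\alpha_k,\beta_{k'}\rangle=-[k=k'].
\]
By Lemma~\ref{lem:trans}(ii), for all $j$ and $k$ there is a linear combination $b_{j,k}$ of the indicator vectors of the middle windows of gadget $j$ such that $u(b_{j,k})=\alpha_k$ and $v(b_{j,k})=\beta_k$. Lemma~\ref{lem:trans}(i) and the symmetry of $Q$ give
\begin{align}
b_{j,k}\T Q^{-1}b_{j',k'}&=-[k=k']&&\text{for }j\neq j',\label{eq:pair}\\
\one_i\T Q^{-1}b_{j,k}&=0&&\text{for every end window }W_i.\label{eq:ends}
\end{align}
Let $\Gamma$ be the least common denominator of the coefficients of all these linear combinations and of the entries of all the vectors $Q^{-1}b_{j,k}$.

These objects depend only on $K$ and $d$. They come from a fixed number of successive stages of Gaussian elimination, so they can be computed in time $(K+d)^{O(1)}$. In particular, $\Gamma$ and all the numbers above have $(K+d)^{O(1)}$ bits.

\paragraph*{States}
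Gadget $j$ has one state for each $F=(F_1,\dots,F_d)\in\mathcal F_j$. Its outputs $\sigma_{j,i}(F)$ are the coefficients in
\[
b_j(F):=\Gamma\sum_{k=1}^dF_kb_{j,k}=\sum_{i=1}^p\sigma_{j,i}(F)\,\one_{e_j+i},
\]
where the coefficients outside the middle windows are zero. Its price is
\begin{equation}\label{eq:price}
\gamma_j(F)=\Gamma^2\|F\|^2+b_j(F)\T Q^{-1}b_j(F)-2\sum_{i=1}^p\sigma_{j,i}(F)^2.
\end{equation}
The outputs, the prices and the entries of $Q^{-1}b_j(F)$ are integers. Let $B\geq1$ be the least integer that bounds all their absolute values. Use $U=3KB$ in every selection gadget, and give the transmission variables the range $\{-KB,\dots,KB\}$.

This completes the program. All its numbers are at most $2^{(K+d)^{O(1)}}q^{O(1)}$ in absolute value. Let $H$ be the unit interval graph obtained from it by Lemma~\ref{lem:counter}.

\section{Gadget partitions}

By Lemma~\ref{lem:counter}, it is enough to study the minimum of $\Phi$. Write $\pi_{j,t}$ for the function $\pi_t$ of gadget $j$, and put $S_{j,i}=X_{j,2i-1}+X_{j,2i}$. Then
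\[
\Phi=\Psi+\sum_{j=1}^K\sum_{t=2}^{2p-1}\pi_{j,t}(X_{j,t}),
\]
where $\Psi$ is the quadratic form
\[
\Psi=\sum_{j,t}(X_{j,t}+X_{j,t+1})^2+2\sum_{j,i}S_{j,i}\,\one_{e_j+i}\T y+y\T Qy.
\]

\begin{lemma}\label{lem:psd}
For all real values of the variables, $\Psi\geq\frac12\sum_{j,t}(X_{j,t}+X_{j,t+1})^2$. In particular, $\Psi$ is convex.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, every real $S$ and every window $W_i$ satisfy
\[
|2S\,\one_i\T y|\le\tfrac12S^2+2(\one_i\T y)^2\le\tfrac12S^2+4r\sum_{t\in W_i}y_t^2.
\]
Each index lies in at most two windows. So the middle term of $\Psi$ is at least $-\frac12\sum_{j,i}S_{j,i}^2-8r\|y\|^2$. Each $S_{j,i}^2$ is a term of the first sum of $\Psi$, and $y\T Qy\geq8r\|y\|^2$.
\end{proof}

We say that a selection gadget \emph{is in state} $F$ if all its interior variables equal their targets for that state.

\begin{lemma}\label{lem:state}
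If $\Phi\le0$, then every selection gadget is in some state.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:select}, the sum of all the $\pi_{j,t}(X_{j,t})$ is at least $-KB$. If some interior variable is not at a target, this sum is at least $U/2-KB>0$. As $\Psi\geq0$, all interior variables must be at targets.

If two consecutive interior variables are at targets of different states, then $|X_{j,t}+X_{j,t+1}|\geq4U-B\geq3U$. Lemma~\ref{lem:psd} then gives $\Phi\geq\frac92U^2-KB>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:value}
Let $F^j\in\mathcal F_j$ for $1\le j\le K$. Among the assignments in which gadget $j$ is in state $F^j$ for every $j$, the minimum of $\Phi$ is $\Gamma^2\|F^1+\dots+F^K\|^2$.
\end{lemma}

\begin{proof}
Only the ends of the rails and the transmission variables are free, and they occur only in $\Psi$. Set the ends to their targets, so that $S_{j,i}=\sigma_{j,i}(F^j)$ for all $j$ and $i$. Put $b=\sum_jb_j(F^j)$ and $y=-Q^{-1}b$. This is an integer assignment within the ranges.

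At this point, the gradient of $\Psi$ with respect to $y$ is $2b+2Qy=0$. The derivative with respect to $X_{j,1}$ is $2S_{j,1}+2\one_{e_j+1}\T y$. It vanishes by~\eqref{eq:ends} and because $\sigma_{j,1}=0$. The same holds for $X_{j,2p}$. Since $\Psi$ is convex, this assignment attains the minimum.

We have $X_{j,2i-1}+X_{j,2i}=\sigma_{j,i}(F^j)$ for $i\le p$ and $X_{j,2i}+X_{j,2i+1}=\sigma_{j,i}(F^j)$ for $i<p$. Since $\sigma_{j,p}=0$, we obtain
\[
\Phi=2\sum_{j,i}\sigma_{j,i}(F^j)^2-b\T Q^{-1}b+\sum_j\gamma_j(F^j).
\]
By~\eqref{eq:pair},
\[
b\T Q^{-1}b=\sum_jb_j(F^j)\T Q^{-1}b_j(F^j)-\Gamma^2\sum_{j\neq j'}\langle F^j,F^{j'}\rangle,
\]
where the last sum is over ordered pairs. Substituting~\eqref{eq:price} finishes the proof.
\end{proof}

\paragraph*{Reduction}
By Lemmas~\ref{lem:state} and~\ref{lem:value}, the Vector Sum instance has a solution if and only if $\min\Phi\le0$. By Lemma~\ref{lem:counter}, this happens if and only if $H$ has a cut of value at least $\frac12|E(H)|+\frac14(|V(H)|-c_1)$. We have proved the following.

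\begin{lemma}\label{lem:reduction}
An instance of Vector Sum can be transformed in time $2^{(K+d)^{O(1)}}q^{O(1)}$ into an equivalent instance of $\maxcut$ on a unit interval graph with a layout in $O((K+d)^2)$ columns. All implied constants are absolute.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:hard}]
We use a standard encoding of constraints by vectors; compare~\cite{ALW}. Consider variables whose values are positive integers, and constraints given by lists of allowed tuples. Introduce a coordinate $(z,C)$ for each constraint $C$ and each variable $z$ in it.
\begin{itemize}
\item A variable $z$ gets a list with one vector for each of its values $a$. This vector equals $a$ in all coordinates $(z,C)$ and $0$ elsewhere.
\item A constraint $C$ gets a list with one vector for each allowed tuple $(a_z)_z$. This vector equals $-a_z$ in each coordinate $(z,C)$ and $0$ elsewhere.
\end{itemize}
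The choices with sum zero correspond to the satisfying assignments. If a list is empty, the answer is no.

Finding a clique of size $k$ in a graph on $n$ vertices is W[1]-hard~\cite{DF}. It is expressed by $k$ variables and $\binom k2$ adjacency constraints, which gives $K+d=O(k^2)$ and $q\le n^2$. Lemma~\ref{lem:reduction} produces, in time $2^{k^{O(1)}}n^{O(1)}$, a unit interval graph with independence number $O(k^4)$. This proves W[1]-hardness. A polynomial-time algorithm would in particular be fixed-parameter tractable, and so would give $\mathrm{FPT}=\mathrm{W[1]}$.

Now take a $3$-SAT formula on $n$ variables, and split them into $k\geq3$ groups of size at most $\lceil n/k\rceil$. Regard each group as one variable, whose values number its truth assignments. For every three groups, impose the constraint that all clauses within their union hold. Then $K+d=O(k^3)$ and $q\le8^{\lceil n/k\rceil}$.

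The reduction takes time $2^{O(k^a+n/k)}$ for an absolute constant $a\geq1$. With $k=\lceil n^{1/(a+1)}\rceil+2$, the running time and the number $N$ of vertices are $2^{O(n^{a/(a+1)})}$. The last statement of the theorem follows with $\varepsilon=1/(2a)$ and $\delta=1/(2a+2)$.
\end{proof}

\section{The algorithm}

We now prove Theorem~\ref{th:algo}. The algorithm corrects a coloring in rounds. In each round it guesses how many wrongly colored intervals have endpoints in each of a few segments of the line, and solves a linear problem to decide which intervals to recolor. Guessing aggregate data and then linearizing is the idea behind the approximation schemes of Arora et al.~\cite{AKK} and of Frieze and Kannan~\cite{FK}. Here we show that each round halves a suitable measure of the remaining error, so that $O(\log N)$ rounds give an exact optimum.

\paragraph*{Cells}
Let $G$ be an interval graph with $N\geq2$ vertices and no induced $K_{1,c+1}$. Compute a model in polynomial time~\cite{BL} and make all endpoints distinct. We identify a vertex $v$ with its interval $[v^-,v^+]$.

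Repeat the following while intervals remain. Take the remaining interval with the smallest right endpoint. Choose a point just to the left of that endpoint, with no other endpoint in between, and discard all intervals that contain this point. The intervals taken are pairwise disjoint, and each contains exactly one chosen point. An interval containing $t\geq2$ chosen points is thus the center of an induced $K_{1,t}$.

Apply an increasing bijection of the line that sends the chosen points to $1,2,\dots$ and all endpoints into $(0,N+1)$, avoiding the integers. Now every interval contains at least one and at most $c$ integers.

For $0\le j\le N$, \emph{cell} $j$ is $(j,j+1)$. Let $S_j$ be the set of intervals that start in cell $j$, and $T_j$ the set of those that terminate in it. For other $j$, these sets are empty. The sets $S_j$ and $T_j$ are disjoint cliques, and
\[
T_j\subseteq S_{j-c}\cup\dots\cup S_{j-1}.
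\]
There are no edges between $S_i$ and $S_{i'}$ if $|i-i'|>c$.

A \emph{subdivision} splits each cell into subintervals, called \emph{segments}. Only the resulting partition of the endpoints matters. The \emph{order} of a subdivision is the largest number of segments in one cell. For $D\subseteq V(G)$ and $J\subseteq\mathbb R$, let $\lambda_D(J)$ and $\rho_D(J)$ be the numbers of intervals of $D$ that start and terminate in $J$, respectively. The \emph{defect} of $D$ is
\[
\max_j\ \sum_{J\text{ a segment of cell }j}\lambda_D(J)\,\rho_D(J).
\]
A vector $y$ indexed by $V(G)$ is \emph{balanced} if, for every segment $J$, it sums to zero over the intervals starting in $J$, and also over those terminating in $J$.

\begin{lemma}\label{lem:balanced}
Let $x,y\in\{-1,0,1\}^{V(G)}$ have supports $X,Y$, and let $y$ be balanced. Then
\[
|x\T Ay|\le\sum_J\bigl(\rho_X(J)\lambda_Y(J)+\lambda_X(J)\rho_Y(J)\bigr),
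\]
where the sum is over all segments.
\end{lemma}

\begin{proof}
For all $u,v$, including $u=v$, we have $A_{uv}=1-[u^+<v^-]-[v^+<u^-]$. Fix $u$. We have $\sum_vy_v=0$. In $\sum_vy_v[u^+<v^-]$, the intervals starting in any one segment that does not contain $u^+$ contribute zero in total. So this sum is at most $\lambda_Y(J)$ in absolute value, where $J$ is the segment containing $u^+$. The last term is symmetric. Summing over $u\in X$ gives the bound.
\end{proof}

\paragraph*{Rounds}
Put
\[
L=\lfloor\log_2N\rfloor+1,\qquad h=648c,\qquad R=39L(2h+1).
\]
A \emph{hint} for $S_i$ consists of a subdivision of order at most $R$ of cells $i,\dots,i+c$, together with two numbers in $\{0,\dots,N\}$ for each segment and each color. There are $N^{O(cR)}=2^{O(c^2L^2)}$ possible hints for $S_i$.

A \emph{round} receives a coloring $s$ and one hint for each $S_i$. Call $F\subseteq S_i$ \emph{feasible} if, for each segment and color, the numbers of intervals of $F$ of that color that start and terminate in that segment are the two numbers in the hint. The round chooses a feasible set $F_i$ that maximizes $\sum_{v\in F_i}s_v(As)_v$, or takes $F_i=\emptyset$ if no set is feasible. Then it switches the colors on all the $F_i$ simultaneously.

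To find $F_i$, regard each interval of $S_i$ as an edge between the segments of its two endpoints. For each color, we need a subgraph of maximum weight with prescribed degrees in a bipartite multigraph. This is a minimum-cost flow problem, and we fix a deterministic polynomial-time procedure for it. The new colors on $S_i$ then depend only on its hint and on the old colors on $S_{i-c},\dots,S_{i+c}$.

\begin{lemma}\label{lem:round}
Let $s^*$ be an optimal coloring, and let $s$ differ from $s^*$ exactly on $D$. Suppose that $D$ has defect $\delta$ in a subdivision of order at most $R$. Then there are hints for which the round turns $s$ into a coloring $s'$ with the following properties.
\begin{enumerate}
\item[(i)] If $\delta=0$, then $s'$ is optimal.
\item[(ii)] If $\delta>0$, then the set $D'$ on which $s'$ differs from $s^*$ has defect at most $\delta/2$ in some subdivision of order at most $R$.
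\end{enumerate}
\end{lemma}

\begin{proof}
For each $i$, take the hint formed by the given subdivision and by the numbers that make $D\cap S_i$ feasible. Put
\[
g=As^*,\qquad d=(s-s^*)/2,\qquad d'=(s'-s^*)/2.
\]
Let $d'_i$ be the restriction of $d'$ to $S_i$, extended by zeros.

A \emph{move} is a vector $z$ with $z_v\in\{0,-s^*_v\}$ for all $v$. Every restriction of $d'$ is a move. The energy of the coloring $s^*+2z$ exceeds that of $s^*$ by $4(g\T z+z\T Az)$. Hence
\begin{equation}\label{eq:opt}
g\T z+z\T Az\geq0\qquad\text{for every move }z.
\end{equation}
If a move has sum zero and is supported on a clique, then $z\T Az=0$, and so $g\T z\geq0$. Applying this to $y-z$, we get the following fact.
\begin{itemize}
\item[$(*)$] If $y$ is a move supported on a clique, $z$ is a restriction of $y$, and both have sum zero, then $g\T z\le g\T y$.
\end{itemize}

\emph{Step 1: the linear term is small.}
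On $S_i$ we have $d'_v=s_v\bigl([v\in D]-[v\in F_i]\bigr)$. Both $D\cap S_i$ and $F_i$ are feasible. So $d'_i$ is balanced, and
\[
\lambda_{D'\cap S_i}(J)\le2\lambda_{D\cap S_i}(J),\qquad
\rho_{D'\cap S_i}(J)\le2\rho_{D\cap S_i}(J)
\]
for every segment $J$. In particular, $d'$ is balanced and $D'$ has defect at most $4\delta$.

The choice of $F_i$ gives $(As)\T d'_i\le0$. Since $g=As-2Ad$, Lemma~\ref{lem:balanced} yields
\begin{equation}\label{eq:linear}
g\T d'_i\le-2d\T Ad'_i\le4\sum_J\bigl(\rho_D(J)\lambda_{D\cap S_i}(J)+\lambda_D(J)\rho_{D\cap S_i}(J)\bigr).
\end{equation}
If $\delta=0$, then~\eqref{eq:linear} gives $g\T d'\le0$, and Lemma~\ref{lem:balanced} gives ${d'}\T Ad'=0$. So $s'$ is optimal, which proves~(i).

From now on, let $\delta>0$ and fix a cell $j$. Sum~\eqref{eq:linear} over $j-c\le i\le j$. The first products involve only segments in $c+1$ cells, and the second only segments in $2c$ cells. Therefore
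\[
\sum_{i=j-c}^jg\T d'_i\le4(3c+1)\delta\le16c\delta=:\eta.
\]

Let $z$ be a restriction of $d'$ to a subset of $S_j\cup T_j$ that has sum zero on $S_j$ and on $T_j$. Since $d'_i$ is balanced, $d'$ has sum zero on each $S_i\cap T_j$, and hence on $T_j$. Using $(*)$ in the cliques $S_j$, $T_j$ and $S_i$, we obtain
\[
g\T(z|_{S_j})\le g\T d'_j,\qquad
g\T(z|_{T_j})\le g\T(d'|_{T_j})=\sum_{i=j-c}^{j-1}g\T(d'|_{S_i\cap T_j})\le\sum_{i=j-c}^{j-1}g\T d'_i.
\]
Thus $g\T z\le\eta$. By~\eqref{eq:opt}, every such $z$ satisfies
\begin{equation}\label{eq:quad}
z\T Az\geq-\eta.
\end{equation}

\emph{Step 2: few parts of the cell contain many errors of both kinds.}
Write $\lambda,\rho$ for $\lambda_{D'},\rho_{D'}$, and put $\theta=\eta/L$. Scan the segments of cell $j$ from left to right and merge them into \emph{runs}. A run $J$ is closed as soon as $\lambda(J)\rho(J)>\theta$. This gives $t$ runs and a possibly empty remainder, whose product is at most $\theta$. We claim that $t\le19L$.

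Classify the runs by the value of $\lfloor\log_2\rho(J)\rfloor$. There are at most $L$ classes. So we can form at least $(t-3L)/4$ disjoint quadruples of runs, each within one class. Consider a quadruple $J_1,J_2,J_3,J_4$, listed from left to right, and put
\[
\alpha=\tfrac12\min_k\rho(J_k),\qquad\beta=\tfrac12\min_k\lambda(J_k).
\]
As $d'$ is balanced, it equals $1$ on exactly half of the intervals of $D'$ that terminate in a given run, and likewise for those that start in it. In particular, $\alpha$ and $\beta$ are integers. The run with the smallest $\lambda$ has $\rho<4\alpha$ and $\lambda\rho>\theta$, so $\alpha\beta>\theta/8$.

Give each quadruple an independent uniformly random sign $\epsilon\in\{-1,1\}$, and pick for it
\begin{itemize}
\item $\alpha$ intervals terminating in $J_1$ with $d'_v=\epsilon$, and $\alpha$ intervals terminating in $J_3$ with $d'_v=-\epsilon$;
\item $\beta$ intervals starting in $J_2$ with $d'_v=\epsilon$, and $\beta$ intervals starting in $J_4$ with $d'_v=-\epsilon$.
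\end{itemize}
Let $z$ be the restriction of $d'$ to all the intervals picked. It has sum zero on each of the cliques $S_j$ and $T_j$. Hence
\[
z\T Az=2\sum_{u\in T_j}\sum_{v\in S_j}z_uz_v\,[v^-<u^+].
\]
In every non-zero term, $u^+$ and $v^-$ lie in different runs, and these runs determine the bracket. So two different quadruples together contribute a fixed multiple of the product of their signs, which has expectation zero. Within one quadruple, only the pairs with $u^+\in J_3$ and $v^-\in J_2$ count. They contribute $-2\alpha\beta<-\theta/4$.

Taking expectations in~\eqref{eq:quad} shows that there are at most $4\eta/\theta=4L$ quadruples. Hence $t\le19L$.

\emph{Step 3: the new subdivision.}
Split each run into its last segment and the rest. Together with the remainder, this divides cell $j$ into at most $2t+1\le39L$ parts. The last segments are old segments, so their products $\lambda\rho$ sum to at most $4\delta$. Each of the other parts has product at most $\theta$, and there are at most $t+1$ of them. So the sum of all products is at most
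\[
20L\theta+4\delta\le324c\delta.
\]
Finally, refine each part $J$ with $\rho(J)>0$. List the right endpoints of $D'$ in $J$ in order, and put every $\lceil\rho(J)/h\rceil$-th of them into a segment containing no other endpoint. There are at most $h$ such segments, and each has product zero. They leave at most $h+1$ other pieces of $J$, each with fewer than $\rho(J)/h$ right endpoints of $D'$. The products of the pieces of $J$ therefore sum to at most $\lambda(J)\rho(J)/h$.

Cell $j$ now has at most $R$ segments, and their products sum to at most $324c\delta/h=\delta/2$. Doing this in every cell proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:algo}]
Start with the all-Red coloring, and fix an optimal coloring $s^*$. With one segment per cell, the set on which they differ has defect at most $N^2<4^L$. Defects are integers. By Lemma~\ref{lem:round}, suitable hints reduce the defect to zero within $2L$ rounds, and one more round then gives an optimal coloring. A round whose hints contain only zeros changes nothing. So some choice of hints for exactly $\tau=2L+1$ rounds produces an optimal coloring. Since every choice of hints produces a coloring, it is enough to minimize the final energy over all choices.

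Let $\mathcal H_i$ be the sequence of the $\tau$ hints for $S_i$. It has $2^{O(c^2L^3)}$ possible values. By induction on the rounds, the final colors on $S_i$ depend only on the $\mathcal H_{i'}$ with $|i'-i|\le c\tau$, and can be computed from them in polynomial time. Edges join $S_i$ and $S_{i'}$ only if $|i-i'|\le c$. So the final energy is a sum of $N+1$ terms, each depending on $O(c\tau)$ consecutive members of $\mathcal H_0,\dots,\mathcal H_N$.

Such a sum is minimized by dynamic programming from left to right, where a state records the last $O(c\tau)$ sequences. There are $2^{O(c^3L^4)}$ states at each position, which gives the stated running time.
\end{proof}

\section{Conclusion}

Unless $\mathrm{FPT}=\mathrm{W[1]}$, $\maxcut$ has no polynomial-time algorithm even when all intervals have the same length. Unless NP has quasi-polynomial algorithms, the NP-completeness theorem of~\cite{BR} extends neither to one length nor to any fixed finite set of positive lengths.

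Corollary~\ref{cor:fixed} does not cover models that mix single points with intervals of positive length, since these may contain arbitrarily large induced stars. We have also made no attempt to optimize the constant $\varepsilon$ in Theorem~\ref{th:hard}, and a gap remains between the exponents $1+\varepsilon$ and $4$.

\begin{question}
Can $\maxcut$ on unit interval graphs be solved in time $N^{O(\log N)}$?
\end{question}

\end{document}
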